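# The first quantum correction to the Chandrasekhar limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the second term in the asymptotics of the critical mass of self-gravitating relativistic fermions, for the full many-body Hamiltonian. Hartree–Fock (HF) and Hartree–Fock–Bogoliubov (HFB) theory both give this term correctly. We also prove that Cooper pairing changes the critical particle number of HFB theory by only $o(1)$.

## 1. Results

Fix the number $q\ge1$ of spin states, write $D=-i\nabla$, and consider
$$\sum_{i=1}^N\sqrt{D_i^2+m^2}-\kappa\sum_{i<j}|x_i-x_j|^{-1}\qquad\text{on }\textstyle\bigwedge^NL^2(\mathbb R^3;\mathbb C^q).$$
By scaling, for every $m\geq0$ this operator is bounded below exactly when
$$\kappa\le\kappa_N:=\inf_\Psi\frac{\langle\Psi,\sum_i|D_i|\Psi\rangle}{\langle\Psi,\sum_{i<j}|x_i-x_j|^{-1}\Psi\rangle}.$$
The sequence $\kappa_N$ is positive and nonincreasing. The *Chandrasekhar limit* $N_c(\kappa)$ is the largest $N$ with $\kappa\le\kappa_N$.

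Restricting the infimum to Slater determinants defines $\kappa_N^{\rm HF}\ge\kappa_N$. For real $N$, put
$$\kappa_N^{\rm HFB}=\inf\frac{2\operatorname{Tr}|D|\gamma}{\iint\big(\rho_\gamma(x)\rho_\gamma(y)-|\gamma(x,y)|^2+|\alpha(x,y)|^2\big)|x-y|^{-1}\,dx\,dy}.$$
Here $(\gamma,\alpha)$ runs over the HFB states of [1] with $\operatorname{Tr}\gamma=N$. They satisfy $0\le\gamma\le1$ and $\alpha\alpha^*\le\gamma-\gamma^2$. Let $N_c^{\rm HF}$ and $N_c^{\rm HFB}$ be the corresponding critical masses. Let $N_c^{\alpha=0}$ be the critical mass of HFB theory restricted to states $(\gamma,0)$.

**Previous results.** Following Lieb and Thirring [2], Lieb and Yau [3] proved Chandrasekhar's formula
$$\kappa_N\sim\tau_c\,q^{-1/3}N^{-2/3},\qquad\tau_c\approx2.677.\tag{1.1}$$
The best remainder I know of is the relative error $O(N^{-1/9})$ in Frank, Hoffmann-Ostenhof, Laptev and Solovej [4]. It locates $N_c$ to within $O(N^{8/9})$ particles.

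Lenzmann and Lewin [1] proved (1.1) for HFB theory, constructed minimizers below the critical mass, and raised the question of pairing. Chen, Guo, Nam and Ou Yang [5] showed that, for large $N$, the infimum $\kappa_N^{\rm HFB}$ is attained and $N\mapsto\kappa_N^{\rm HFB}$ is the inverse function of $N_c^{\rm HFB}$.

We show that the true correction to $N_c$ has order $N^{1/3}$, and we compute it.

**Theorem 1.** *As $N\to\infty$,*
$$\frac1{\kappa_N}=\frac{q^{1/3}N^{2/3}}{\tau_c}-\frac1\pi-\frac{2q}{27\pi}+o(1).$$
*Equivalently, as $\kappa\to0$,*
$$N_c(\kappa)=q^{-1/2}\Big(\frac{\tau_c}\kappa\Big)^{3/2}\Big(1+\frac{27+2q}{18\pi}\,\kappa+o(\kappa)\Big).$$
*The same expansions hold in HF and HFB theory.*

The term $1/\pi$ comes from exchange, and $2q/(27\pi)$ is a gradient correction. They are the stellar analogues of the Dirac and Schwinger corrections for atoms, established by Fefferman and Seco [6].

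**Theorem 2.** *Optimizers of $\kappa_N^{\rm HFB}$ satisfy $\operatorname{Tr}\alpha^*\alpha=o(N^{2/3})$. Moreover,*
$$0\le N_c^{\alpha=0}(\kappa)-N_c^{\rm HFB}(\kappa)\to0\qquad(\kappa\to0).$$

Theorem 2 bounds the effect of pairing. It does not decide whether $\alpha$ vanishes exactly.

**Method.** The mean-field operator has a symbol that is singular on the Fermi surface, so smooth two-term asymptotics do not apply to it. We use commutator sum rules, in the spirit of Harrell and Stubbe [7], to reduce second-order asymptotics to leading-order ones (§§3–4). A stability estimate (§5) then settles the effective theories (§6).

For the many-body problem (§7), we localize the wave function so that all mesoscopic particle numbers are almost deterministic. Shorter scales are treated by particle–hole estimates related to those of Bach and of Graf and Solovej [8].

## 2. The classical star

Let $u$ be the radial solution of the Lane–Emden equation $-\Delta u=u_+^3$ with $u(0)=1$. It is strictly decreasing, vanishes at $|x|=R$, and tends to $-\mu<0$. Set
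$$G(x)=\frac1{4\pi|x|},\quad\|n\|_G^2=\int n\,(G*n),\quad n_0=u_+^3,\quad M=\int n_0,\quad I=\int u_+^4=\int_{u>0}|\nabla u|^2.$$
Then $u+\mu=G*n_0$. Pohozaev's identity gives $I=2\mu M$, so $\|n_0\|_G^2=3I/2$ and $\mu<1/2$. We use the sharp inequality [3, 9]
$$\tfrac12\|n\|_G^2\le\tfrac34\Big(\frac1M\int n\Big)^{2/3}\int n^{4/3}\qquad(n\ge0).\tag{2.1}$$
Its optimizers of mass $M$ are the functions $s^3n_0(s(\cdot-a))$. In this notation $\tau_c=(6\pi^2M^2)^{1/3}/(4\pi)$.

**Units.** Put $\beta=q/(6\pi^2)$ and $\varepsilon=M/N$. Define $h$ by $\varepsilon=h^3/\beta$, and put $p=hD$, $\omega=p/|p|$ and
$$\mathsf T=\varepsilon\sum_i|p_i|,\qquad\mathsf U=\varepsilon^2\sum_{i<j}G(x_i-x_j).$$
The best constant in $\mathsf T\ge\lambda\mathsf U$ is $\lambda=4\pi\beta\kappa_N/h^2$. Formula (1.1) says that $\lambda\to1$, and Theorem 1 is equivalent to
$$\lambda=1+\Big(\frac19+\frac3{2q}\Big)h^2+o(h^2).\tag{2.2}$$

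We write $\rho[A]$ for the density of an operator $A$. For $0\le\gamma\le1$, let $n=\varepsilon\rho[\gamma]$ and $\mathsf T(\gamma)=\varepsilon\operatorname{Tr}|p|\gamma$. If $\operatorname{Tr}\gamma=N$, then Daubechies' inequality and coherent states (see [3, 4]) give
$$\int n^{4/3}\lesssim\mathsf T(\gamma),\qquad\tfrac34\int\tilde n^{4/3}\le\mathsf T(\gamma)+Ch^{1/2},\tag{2.3}$$
where $\tilde n$ is a mollification of $n$ at scale $h^{1/2}$. We also use Kato's inequality $|x|^{-1}\le\frac\pi2|D|$ and Calderón's bound $\|[|D|,c]\|\lesssim\|\nabla c\|_\infty$.

The Fermi surface $\Sigma=\{|p|=u(x)>0\}$ carries the flow $\Phi_\tau$ given by $\dot x=\omega$, $\dot p=\nabla u$. The flow preserves the measure
$$d\mathfrak m=q(2\pi)^{-3}\delta(|p|-u)\,dx\,dp=3\beta u_+^2\,dx\,\frac{d\omega}{4\pi}.$$

**Lemma 3.**

(a) *Suppose $n_k\geq0$, $\int n_k=M$, $\int n_k^{4/3}\le C$, $\|n_k\|_G\ge c>0$, and the deficit in (2.1) tends to $0$. Then, after translations, a subsequence converges in $\|\cdot\|_G$ to an optimizer.*

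(b) *Let $Z=\operatorname{span}\{\partial_jn_0,\ 3n_0+x\cdot\nabla n_0\}$. There is $c_0>0$ such that*
$$\|y\|_G^2\le(1-c_0)\int\frac{y^2}{3u^2}$$
*for all $y$ supported in $\{|x|\le R\}$ that have $\int y=0$ and are $G$-orthogonal to $Z$.*

(c) *The periodic points of $\Phi$ have $\mathfrak m$-measure zero.*

*Proof.* (a) Distances below $r$ and above $1/r$ contribute $O(r^{1/2})$ to $\|n_k\|_G^2$. Hence, after translations, $n_k\rightharpoonup n\ne0$ along a subsequence. Cut along slowly growing spheres to write $n_k=n_k'+n_k''$, where $\int n_k'\to\int n$, $\|n_k'-n\|_G\to0$ and $n_k''\rightharpoonup0$. If $\int n<M$, then (2.1) applied to both parts keeps the deficit away from $0$. So $\int n=M$, and $n$ is an optimizer.

(b) The second variation of (2.1) gives the inequality with $c_0=0$ whenever $\int y=0$. The form $\|y\|_G^2$ is compact on $L^2(\{|x|<R\},u^{-2}dx)$. It therefore suffices to show that equality forces $y\in Z$.

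Equality gives $y=3u_+^2\phi$ with $\phi=G*y+\text{const}$, so $-\Delta\phi=3u_+^2\phi$. The regular radial solutions are the multiples of $u+x\cdot\nabla u$. In angular momentum one, $u'$ is a solution of constant sign. So $-\Delta-3u_+^2$ is nonnegative in that sector, with kernel spanned by $u'$. It is strictly positive in all higher sectors.

(c) The function $f(r)=ru(r)$ satisfies $f''=-ru^3<0$ on $(0,R)$. An orbit with angular momentum $0<L<\max f$ turns, in one radial period, by the angle
$$\Theta(L)=2\int_{f>L}\frac{L\,dr}{r\sqrt{f^2-L^2}}.$$
This function is real analytic. It tends to $\pi$ as $L\to0$, and to $2\pi/\max f$ as $L\to\max f$. Monotonicity of $u$ gives $u'\le-ru^3/3$ on $(0,R)$. Hence $u^{-2}\ge1+r^2/3$ and $\max f<\sqrt3<2$. Thus $\Theta$ is not constant, and only countably many $L$ give periodic orbits. ∎

## 3. One-body estimates

Fix a real $w\in C_c^\infty$. In §§3–4 we consider
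$$H=|p|-v,\qquad v=u+tw,$$
and all limits are taken as $(h,t)\to(0,0)$. Let $\hat v$ denote the Fourier transform of $v+\mu$. Uniformly for small $t$,
$$v\in W^{4,\infty},\qquad\int\langle\eta\rangle^3|\hat v|\lesssim1,\qquad|v+\mu|\lesssim\langle x\rangle^{-1},\qquad v^2+|\nabla v|^2\gtrsim1.$$
The spectrum below $\mu$ consists of eigenvalues $E_i>-2$, with eigenfunctions $\varphi_i$. For $h\le e\le4$, put
$$P=1(H<0),\quad Q=1-P,\quad P_*=1(H\le\mu/2),\quad P_e=1(|H|\le e)P_*.$$

Choose a ball $\mathcal B$ centered at $0$ such that $v<-3\mu/4$ outside $\frac12\mathcal B$. Then $\tilde H=H+3\cdot1_{\mathcal B/2}\ge3\mu/4$. If $\zeta$ is Lipschitz and vanishes on $\frac12\mathcal B$, then
$$\zeta P_*=\int_0^\infty\mathrm e^{-s\tilde H}[|p|,\zeta]P_*\mathrm e^{sH}\,ds.$$
Hence $\|\zeta P_*\|\lesssim h\|\nabla\zeta\|_\infty$. In particular,
$$\|1_{\mathcal B^c}P_*\|\lesssim h,\qquad\|\langle x\rangle P_*\|\lesssim1.\tag{3.1}$$

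We also need commutators with Fourier multipliers. Suppose $|\partial^j\theta(p)|\lesssim(|p|+\delta)^{-j}$ for $j\le2$. We have
$$[H,\theta]=\int\hat v(\eta)\,\mathrm e^{i\eta x}\big(\theta(p+h\eta)-\theta(p)\big)\,d\eta.$$
Estimate first and second differences by Taylor's formula when the total increment is below $(|p|+\delta)/2$, and trivially otherwise. This gives
$$\|[H,\theta]f\|\lesssim h\|(|p|+\delta)^{-1}f\|,\qquad\|[H,[H,\theta]]f\|\lesssim h^2\|(1+(|p|+\delta)^{-2})f\|.\tag{3.2}$$
The first bound also holds for $\theta=\omega$ with $\delta=h$.

**Lemma 4.** *For all $e\ge h$ we have $\rho[1(|H|\le e)]\lesssim h^{-3}(e+e^3)$ pointwise. For $h\le e\le4$, both $\rho[p_lP_ep_l]$ and $\operatorname{Tr}P_e$ are $O(eh^{-3})$.*

*Proof.* We have $p^2-v^2=(2|p|-H)H+[|p|,v]$. Pair this with the Morawetz multiplier $(\partial_r+1/r)g$, where $r=|\cdot-x|$. Use Hardy's inequality and
$$\operatorname{Re}\langle-\Delta g,(\partial_r+1/r)g\rangle\ge2\pi|g(x)|^2.$$
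The result is
$$h^3|g(x)|^2\lesssim\big(\|(2|p|-H)Hg\|+h\|g\|\big)\|pg\|+h\|vg\|\|g\|.\tag{3.3}$$
Note that $2|p|-H=H+2v$. Apply (3.3) to $g=f$ and to $g=p_lf$, where $f$ is a unit vector in the relevant spectral subspace, using $[H,p_l]=-ih\partial_lv$. The supremum over $f$ gives the density bounds. The trace bound then follows from (3.1). ∎

**Lemma 5.** *Let $S(\delta)=\|1(|p|\le\delta)P_e\|_{\rm HS}^2$. Then $S(\delta)\lesssim\delta^3h^{-3}$ for all $\delta$, and $S(\delta)\lesssim\delta^{9/4}eh^{-3}$ for $\delta\ge h/e$.*

*Proof.* The eigenvalue equation reads
$$(h|\xi|+\mu-E_i)\hat\varphi_i(\xi)=((v+\mu)\varphi_i)^\wedge(\xi).$$
Since $(v+\mu)/\langle x\rangle\in L^2$, Bessel's inequality and (3.1) give $\sum_{E_i\le\mu/2}|\hat\varphi_i(\xi)|^2\lesssim1$. This proves the first bound.

Now let $\max(e,h/e)\le\delta\le1$. Let $\theta(p)$ be a smooth cutoff equal to $1$ for $|p|\le\delta$ and to $0$ for $|p|\ge2\delta$. If $f\in\operatorname{Ran}P_e$ is a unit vector and $g=\theta f$, then (3.2) gives
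$$\|Hg\|\lesssim e,\qquad\|H^2g\|\lesssim e^2,\qquad\|pg\|+\|vg\|\lesssim\delta.$$
Also $\||p|Hg\|\lesssim\delta e$, because $|p|[v,\theta]=[v,|p|\theta]-[v,|p|]\theta=O(h)$. By (3.3), $\rho[\theta P_e\theta]\lesssim\delta^2eh^{-3}$.

Next, $v\theta=|p|\theta-\theta H+[v,\theta]$. Here $\|[v,\theta]\|\lesssim h/\delta\le\delta$ and $\|[v,\theta]1(|p|>4\delta)\|\lesssim(h/\delta)^3\le\delta^3$. Hence
$$\|v\theta P_e\|_{\rm HS}^2\lesssim\delta^2S(4\delta)+\delta^6eh^{-3}.$$
For small $K\delta$, the set $\{|v|\le K\delta\}$ has volume $O(K\delta)$. Treating this set and its complement separately gives
$$S(\delta)\le C_K\delta^3eh^{-3}+CK^{-2}S(4\delta).$$
Fix $K$ large and iterate until $\delta$ has order one. We obtain $S(\delta)\lesssim\delta^3eh^{-3}$.

In the remaining range $h/e\le\delta\le e$, monotonicity of $S$ and the first bound give $h^3S(\delta)\lesssim\min(\delta^3,e^4)\le\delta^{9/4}e$. ∎

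Sums over $e$ will run over the values $e=2^jh\le4$, $j\ge0$. Let $\Pi_h=1(-h\le H<0)$, and let $\Pi_e=1(-e\le H<-e/2)$ for $e>h$. Define
$$[A]_e=(h^3/e)^{1/2}\|QA\Pi_e\|_{\rm HS},\qquad A\circ B=\tfrac12(AB+BA).$$

**Lemma 6.** *Put $\delta=h/e$, and let $c$ be a function of $x$.*

(a) *$[A]_e\lesssim\delta^{9/8}$ for $A\in\{\omega_l,v,\partial_lv,p_l\}$.*

(b) *$[c]_e+[c\circ p_l]_e\lesssim\delta\|c\|_{W^{1,\infty}}$.*

(c) *$[c]_e\lesssim\min\big\{\|c\|_2,\ \|c\|_{L^2(\mathcal B)}+h^{2/3}\|\nabla c\|_2,\ \delta^{2/5}\|\nabla c\|_2\big\}$ for $c\in\dot H^1$.*

(d) *$[c\circ p_l]_e\lesssim\|vc\|_2+e\|c\|_2+h|\log h|\,\|c\|_{H^1}$.*

*Proof.* For $e>h$, inverting $H-E_i$ on $\operatorname{Ran}Q$ gives
$$[A]_e\le(2/e)\big[[H,A]\big]_e.\tag{3.4}$$
For $e=h$, parts (a) and (b) are immediate from Lemma 4.

(a) By Lemma 5, the Hilbert–Schmidt norms of $(|p|+\delta)^{-1}P_e$ and $(|p|+\delta)^{-2}P_e$, multiplied by $(h^3/e)^{1/2}$, are $O(1)$ and $O(\delta^{-7/8})$ respectively.

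Let $\omega^\delta=p/\sqrt{p^2+\delta^2}$, so that $|\omega-\omega^\delta|\lesssim\delta^2(|p|+\delta)^{-2}$. Apply (3.4) twice to $\omega^\delta$ and use (3.2). This gives $[\omega_l]_e\lesssim\delta^{2-7/8}$.

For $c\in\{v,\partial_lv\}$, Taylor expansion of $|p+h\eta|$ gives
$$\big\|\big(\tfrac ih[H,c]-\nabla c\cdot\omega^\delta\big)f\big\|\lesssim\delta\|(|p|+\delta)^{-1}f\|.$$
Also $[\nabla c\cdot\omega^\delta]_e\lesssim\delta$ by (3.2) and (3.4). Hence $[c]_e\lesssim\delta^2$. The case of $p_l$ follows from $[H,p_l]=-ih\partial_lv$.

(b) Write $c\circ p_l=cp_l-\frac{ih}2\partial_lc$, and use (3.4) with Calderón's bound.

(c) The function $(h^3/e)\rho[P_e]$ is bounded and has mass $O(h^2)$ outside $\mathcal B$. With Sobolev's inequality, this gives the first two bounds. For the third, cut $c$ at frequency $k=\delta^{-2/5}$. By (3.4) and Bernstein's inequality, $[c]_e\lesssim(\delta k^{3/2}+k^{-1})\|\nabla c\|_2$.

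(d) It suffices to estimate $|p|(c\varphi_i)$. The integral formula for $|D|$ gives
$$|p|(c\varphi_i)=c(v+E_i)\varphi_i+\varphi_i|p|c-\frac h{\pi^2}\int\frac{(c(\cdot+z)-c)(\varphi_i(\cdot+z)-\varphi_i)}{|z|^4}\,dz.$$
By Lemma 4 and Minkowski's inequality, the last term contributes at most
$$Ch\|c\|_{H^1}\int\min(|z|,1)\min(|z|/h,1)|z|^{-4}dz\lesssim h|\log h|\,\|c\|_{H^1}.\qquad∎$$

## 4. Sum rules and spectral asymptotics

### 4.1 Three identities

Write $s_-=\max(-s,0)$ and $\rho_k=\rho[H_-^k]$, with $H_-^0=P$. For $F(s)=s_-^k$, $k=1,2$, and with the convention $F'(0)=0$, set
$$K_k(s,s')=\frac{F(s)-F(s')}{s-s'}-\frac{F'(s)+F'(s')}2.$$
This kernel vanishes unless exactly one argument is negative. For $s<0\le s'$ we have $|K_1|\le\frac12$ and $K_2=|s|s'/(|s|+s')\le|s|$. For symmetric $A,B$, define
$$\mathcal C_k(A,B)=2\operatorname{Re}\sum_{E_i<0}\langle QA\varphi_i,K_k(E_i,H)QB\varphi_i\rangle.$$
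Then
$$|\mathcal C_k(A,B)|\lesssim h^{-3}\sum_ee^k[A]_e[B]_e.\tag{4.1}$$
In the spectral representation of $H$, where sums include the continuous spectrum,
$$\sum_{i,j}\frac{F(E_i)-F(E_j)}{E_i-E_j}A_{ij}B_{ji}=-k\operatorname{Tr}(H_-^{k-1}A\circ B)+\mathcal C_k(A,B).\tag{4.2}$$
If $A=i[H,Y]$, the left side equals $\operatorname{Tr}(F(H)\,i[Y,B])$. For $k=2$ it is also the derivative of $\operatorname{Tr}BF(H+sA)$ at $s=0$.

Let $a$ be a real function and $b$ a real vector field, both bounded and Lipschitz. Take $(Y,B)=(D_l,b_l)$, then $(Y,B)=(x_l/h,a\circ p_l)$, and sum over $l$. The second choice is allowed by (3.1). Use $|p|=H+v$ and
$$\sum_l\omega_l\circ(a\circ p_l)=a\circ|p|+\frac{ih}4\sum_l[\omega_l,\partial_la].$$
With vector indices contracted, we obtain
$$\int(\rho_k\operatorname{div}b+k\rho_{k-1}\,b\cdot\nabla v)=\mathcal C_k(\nabla v,b),\tag{4.3}$$
$$\int a\,\big(kv\rho_{k-1}-(k+3)\rho_k\big)=\mathcal C_k(\omega,a\circ p)-k\mathcal R_k(\nabla a),\tag{4.4}$$
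where $\mathcal R_k(g)=\frac h4\sum_l\operatorname{Tr}(H_-^{k-1}\,i[\omega_l,g_l])$.

Finally, take $A=h\partial_hH=|p|$ and $B=a$ in (4.2). Since $Q|p|P=QvP$, identity (4.4) gives
$$(h\partial_h+3)\int a\rho_2=\mathcal C_2(v,a)-\mathcal C_2(\omega,a\circ p)+2\mathcal R_2(\nabla a).\tag{4.5}$$

The classical densities
$$\rho_0^{\rm cl}=\beta h^{-3}v_+^3,\qquad\rho_1^{\rm cl}=\tfrac14\beta h^{-3}v_+^4,\qquad\rho_2^{\rm cl}=\tfrac1{10}\beta h^{-3}v_+^5$$
make all three left sides vanish. So (4.3)–(4.5) also hold with $\rho_k$ replaced by $d_k=\rho_k-\rho_k^{\rm cl}$.

### 4.2 Limits of the right sides

We use three standard facts [10] about operators $\tilde H=\tilde T(p)-\tilde v(x)$ with smooth symbols. They hold uniformly on bounded sets of symbols. Here $\operatorname{Op}$ is Weyl quantization and $b\in C_c^\infty(\mathbb R^6)$.

* **Weyl's law.** For $f\in C_c^\infty$, $\ h^3\operatorname{Tr}f(\tilde H)\operatorname{Op}(b)\to q(2\pi)^{-3}\int f(\tilde T-\tilde v)\,b$.
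* **Egorov's theorem.** For bounded $\tau$, $\ \mathrm e^{i\tau\tilde H/h}\operatorname{Op}(b)\mathrm e^{-i\tau\tilde H/h}=\operatorname{Op}(b\circ\Phi_\tau)+O(h)$. This operator is microsupported in $\operatorname{supp}(b\circ\Phi_\tau)$.
* **Short-time trace formula.** If $\nabla\tilde T\neq0$ on $\operatorname{supp}b$ and $\hat\psi\in C_c^\infty$ is supported close enough to $0$, then
$$h^2\operatorname{Tr}\psi(\tilde H/h)\operatorname{Op}(b)\to q(2\pi)^{-3}\int\psi\int b\,\delta(\tilde T-\tilde v).$$

By uniform approximation of the symbol, (3.1) and Lemma 4, Weyl's law extends to $H_-^k$, $k\ge0$, tested against bounded smooth symbols.

The other two facts hold for $H$ as long as the trajectories from $\operatorname{supp}b$ stay in $\Omega=\{u>0,\ p\ne0\}$. Indeed, choose a smooth $\tilde H$ whose symbol equals that of $H$ near these trajectories. By Duhamel's formula, the two propagators applied to $\operatorname{Op}(b)$ differ by $O(h^\infty)$ in trace norm. Trajectories on $\Sigma$ with $x\times p\ne0$ stay in a compact subset of $\Omega$ for all times.

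**Lemma 7.** (a) *For $\psi\in C_c(\mathbb R)$, $\ h^2\operatorname{Tr}\psi(H/h)\to\mathfrak m(\Sigma)\int\psi$.*

(b) *Let $A\in\{\omega_l,v,\partial_lv\}$ and $B\in\{c,c\circ p_l\}$, where $c$ converges in $C_b^1$ as $t\to0$. Let $\mathsf a,\mathsf b$ be the limiting symbols, and let a dot denote the derivative along $\Phi$. Then*
$$h\,\mathcal C_2(A,B)\to\frac16\int\dot{\mathsf a}\,\dot{\mathsf b}\,d\mathfrak m.$$

*Proof.* By Lemma 4, along a subsequence,
$$h^2\operatorname{Tr}\psi(H/h)\operatorname{Op}(b)\to\int\psi(s)b(z)\,d\nu(s,z)$$
for compactly supported or Schwartz $\psi$. Here $\nu$ is a positive measure on $\mathbb R\times\mathbb R^6$.

No mass escapes to infinity in phase space, by (3.1) and $\|p^2P_*\|\lesssim1$. In a fixed window $|H|\le Kh$, Lemma 5 with $e=h/\delta$ bounds the mass of $\{|p|\le\delta\}$ by $C\delta^{5/4}$ for small $\delta$. Since also $\|HP_{Kh}\|\le Kh$, the measure $\nu$ lives on $\mathbb R\times\Sigma$. The trace formula with a strictly positive $\psi$ shows that the $z$-marginals of $\nu$ are absolutely continuous with respect to $\mathfrak m$.

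Let $\hat\psi\in C_c^\infty$, and let $z_0\in\Sigma$ be nonperiodic with $x\times p\ne0$. Split $\hat\psi$ into a part supported near $0$ and a part vanishing near $0$. Let $b$ be supported close enough to $z_0$. The second part then contributes $O(h^\infty)$, because $\Phi_\tau$ moves $\operatorname{supp}b$ off itself at the times involved. The trace formula applies to the first part. Hence $\int\psi(s)\,\nu(ds,\cdot)=(\int\psi)\,\mathfrak m$ near $z_0$. By Lemma 3(c) and absolute continuity,
$$\nu=ds\otimes\mathfrak m.$$
This proves (a).

Next approximate $\mathsf a,\mathsf b$ in $L^2(\mathfrak m)$ by smooth symbols with compact support near $\Sigma\cap\{x\times p\ne0\}$. By the result just proved, their quantizations approximate $A,B$ in the seminorm $\limsup h\|\cdot P_{Kh}\|_{\rm HS}$. For $\psi_1,\psi_2\in C_c^\infty$, Fourier expansion of $\psi_2$ and Egorov's theorem give
$$h^2\operatorname{Tr}\big(\psi_1(H/h)A\psi_2(H/h)B\big)\to\iint\psi_1(s)\psi_2(s+\xi)\,ds\,d\pi(\xi).\tag{4.6}$$
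Here $\pi$ is the spectral measure of the pair $\mathsf a,\mathsf b$ for the unitary group induced by $\Phi$ on $L^2(\mathfrak m)$. Since $|\dot\omega|\lesssim1/u\in L^2(\mathfrak m)$, both symbols lie in the domain of the generator. Thus $\int\xi^2d\pi=\int\dot{\mathsf a}\dot{\mathsf b}\,d\mathfrak m$.

In $h\,\mathcal C_2(A,B)$, the terms with $E_i<-Kh$ contribute $O(K^{-1/8})$, by Lemma 6(a,b). In the other terms, the part $H>K'h$ contributes $O(K^2(1/K'+h))$, by the commutator bound used for Lemma 6(b). We may therefore apply (4.6) to the continuous kernel $K_2$, which is homogeneous of degree one. Finally, $\int K_2(s,s+\xi)\,ds=\xi^2/6$. ∎

### 4.3 The expansion

**Proposition 8.** (a) *As $(h,t)\to(0,0)$,*
$$\varepsilon\operatorname{Tr}H_-=\frac14\int v_+^4-\frac I{12}h^2+o(h^2).$$

(b) *For $v=u$, the density $n_P=\varepsilon\rho[P]$ satisfies $\|n_P-n_0\|_G=o(h)$.*

*Proof of (a).* Since $s\mapsto s_-$ is Lipschitz and vanishes for $s\geq0$, (3.2) and Lemma 5 give
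$$|\mathcal R_2(g)|\lesssim h\|[H,\omega]P\|_{\rm HS}\|gP\|_{\rm HS}\lesssim h^{-1}\|g\|_\infty.$$
For $g\in C_c^\infty$ we also have $\|[\omega,g]f\|\lesssim h\|(|p|+h)^{-1}f\|$. So the region $|p|\le\delta$ contributes $O(\delta^{1/2})$ to $h\mathcal R_2(g)$. Elsewhere Weyl's law applies, and
$$h\mathcal R_2(g)\to\frac q{4(2\pi)^3}\iint(u-|p|)_+\frac{2\operatorname{div}g}{3|p|}=-\frac\beta4\int u_+^2\,\nabla u\cdot g.$$
By density, this holds for all continuous $g$ vanishing at infinity.

On $\Sigma$ we have $\dot\omega=(\nabla u-(\omega\cdot\nabla u)\omega)/u$. Lemma 7 therefore gives
$$h\,\mathcal C_2(\nabla v,b)\to\frac\beta6\int u_+^2\,\nabla^2u:\nabla b,\qquad h\,\mathcal C_2(v,a)\to\frac\beta6\int u_+^2\,\nabla u\cdot\nabla a,$$
$$h\,\mathcal C_2(\omega,a\circ p)\to\frac\beta3\int u_+\,a\,|\nabla u|^2.$$
Define the following functions on $\{u>0\}$, and extend them by zero:
$$\sigma_1=\tfrac1{12}|\nabla u|^2+\tfrac16u\Delta u,\qquad\sigma_2=\tfrac16\big(u|\nabla u|^2+u^2\Delta u\big).$$
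Take $k=2$ and multiply the right sides of (4.3), (4.4), (4.5) by $h/\beta$. After integration by parts, their limits are respectively
$$\int(\sigma_2\operatorname{div}b+2\sigma_1b\cdot\nabla u),\qquad\int a(2u\sigma_1-5\sigma_2),\qquad2\int a\sigma_2.$$

For fixed $t$, Weyl's law gives $h^3\int ad_2\to0$ as $h\to0$. Integrating (4.5) from $0$ to $h$ at fixed $t$ thus yields
$$h\int ad_2\to\beta\int a\sigma_2.$$
This holds for any weight that converges in $C_b^1$ and whose gradient vanishes at infinity.

Now choose $(a,b)=(v,\nabla v)/(v^2+|\nabla v|^2)$ and add (4.3) and (4.4). The left side is
$$2\int d_1+\int(\operatorname{div}b-5a)\,d_2.$$
The weight $\operatorname{div}b-5a$ is of the kind just treated. It follows that $h\int d_1\to\beta\int\sigma_1=-\beta I/12$, which is (a).

*Proof of (b).* Now $H=|p|-u$. Insert (a) into $\operatorname{Tr}(H-tw)_-\ge\operatorname{Tr}H_-+t\int w\rho_0$. Taking $t=\pm\eta h$ and then $\eta\to0$ gives
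$$h^2\int wd_0\to0\qquad\text{for each }w\in C_c^\infty.\tag{4.7}$$
We must make this uniform for $\|\nabla w\|_2\le1$. The function $d_0$ is radial. By (3.1) and Lemma 4, $\|d_0\|_{L^{6/5}(\mathcal B^c)}\lesssim h^{-4/3}$. So it suffices to consider radial $w$ supported in a fixed ball.

Suppose first that $w$ is smooth and $\int u_+^3w=0$. Put
$$b(x)=\frac{4x}{|x|^3u^4}\int_R^{|x|}u^3w\,r^2dr,\qquad a=\tfrac14\operatorname{div}b.$$
Then $ua+b\cdot\nabla u=w$.

We claim $\|b\|_{H^j}\lesssim\|w\|_{H^j}$ for $j\le2$. Near $r=R$, write $u=(r-R)\tilde u$ with $\tilde u\in C^3$ nonvanishing. Then
$$u^{-4}\int_R^ru^3w\,r'^2dr'=\tilde u^{-4}\int_0^1s^3(\tilde u^3wr^2)(R+s(r-R))\,ds.$$
Near the origin, $b=4u^{-4}x\int_0^1s^2(u^3w)(sx)\,ds$. Minkowski's inequality proves the claim in both regions, and it is clear elsewhere.

Add (4.3) and (4.4) with $k=1$. The terms with $d_1$ cancel, leaving $\int wd_0$ on the left. On the right use (4.1), Lemma 6(a,c,d), and
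$$|\operatorname{Tr}P[A,B]|\lesssim h^{-3}\sum_ee\,[A]_e[B]_e.\tag{4.8}$$
Since $\|ua\|_2\lesssim\|w\|_2$, we find
$$h^2\Big|\int wd_0\Big|\lesssim\|w\|_2+h^{1/8}\|w\|_{H^1}+h|\log h|\,\|w\|_{H^2}.\tag{4.9}$$
The condition $\int u_+^3w=0$ is removed by subtracting a multiple of a fixed test function and using (4.7).

Next, (4.8) with $A=p_l$ and $B$ an arbitrary test function gives $\|\nabla d_0\|_2\lesssim h^{-3}$. So mollifying $w$ with a radial kernel at scale $h^{2/3}$ changes $h^2\int wd_0$ by $O(h^{1/3})\|\nabla w\|_2$. Applying (4.9) to the mollified function gives
$$h^2\Big|\int wd_0\Big|\lesssim\|w\|_2+o(1)\|w\|_{H^1}.$$
Rellich's theorem and (4.7) finish the proof. ∎

## 5. Stability of the mean-field energy

From now on $H=|p|-u$. For $0\le\gamma\le1$, define
$$\Gamma=\gamma-P,\quad\Gamma^+=Q\gamma Q,\quad\Gamma^-=P(1-\gamma)P,$$
$$\mathcal E=\operatorname{Tr}H\Gamma=\operatorname{Tr}|H|(\Gamma^++\Gamma^-),\qquad X=\varepsilon\mathcal E+h^2.$$
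Direct computations give
$$\Gamma^2+(\gamma-\gamma^2)=\Gamma^++\Gamma^-\tag{5.1}$$
and
$$\mathsf T(\gamma)-\tfrac12\|n\|_G^2=\big(\tfrac I4-\varepsilon\operatorname{Tr}H_-\big)+\varepsilon\mathcal E-\tfrac12\|n-n_0\|_G^2-\mu\varepsilon(\operatorname{Tr}\gamma-N).\tag{5.2}$$
By Proposition 8, the first bracket is $Ih^2/12+o(h^2)$.

**Lemma 9.** *If $X\to0$, then*
$$\varepsilon\operatorname{Tr}(1+|p|)(\Gamma^++\Gamma^-)\lesssim X^{1/2},\qquad\int_{\mathcal B^c}n+\varepsilon\operatorname{Tr}|p|1(|p|>5)\gamma\lesssim X.\tag{5.3}$$
*Moreover, the sequence $X^{-1/2}(n-n_0)$ is precompact for $\|\cdot\|_G$.*

*Proof.* By Lemma 4, $\operatorname{Tr}(\Gamma^++\Gamma^-)\lesssim\mathcal E/e+eh^{-3}$ for $h\le e\le\mu/2$. Take $e=X^{1/2}$ and use $|p|\le|H|+1$ to get the first bound.

For the second, use $\gamma\le2P_*+2(1-P_*)\gamma(1-P_*)$. The last term is controlled by $\mathcal E$. For $P_*$, the position bound follows from (3.1). For the momentum bound, let $\theta(p)$ be smooth, zero for $|p|<4$ and one for $|p|>5$. Then
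$$\tfrac12\langle\theta\varphi_i,|p|\theta\varphi_i\rangle\le\langle\theta\varphi_i,(H-E_i)\theta\varphi_i\rangle\lesssim h\|\theta\varphi_i\|.$$
So the left side is $O(h^2)$ for each $E_i\le\mu/2$, which suffices.

For compactness we first treat $f=\varepsilon\rho[\Gamma^\pm]$ by Rumin's argument, as in [11]. Write $|H|=\int_0^\infty1(|H|>e)\,de$. The triangle inequality and Lemma 4 give
$$\varepsilon\mathcal E\ge\int dx\int_h^\infty\big(\sqrt f-C\sqrt{e+e^3}\big)_+^2\,de.$$
The region $f\le Ch$ is covered by $h\int f\lesssim X$. Hence $\int\min(f^2,f^{4/3})\lesssim X$. As above, $\int_{\mathcal B^c}f\lesssim X$. Separating $\mathcal B\cap\{f\le1\}$ from its complement gives
$$\int f|w|\lesssim X^{1/2}\|w\|_{L^2(\mathcal B)}+X^{5/6}\|\nabla w\|_2.$$

For the off-diagonal blocks, (5.1) and Lemma 4 give $\varepsilon\|\Gamma\Pi_e\|_{\rm HS}^2\lesssim X/e$. By Lemma 6(c),
$$\varepsilon|\operatorname{Tr}wQ\Gamma P|\lesssim X^{1/2}\sum_e[w]_e\lesssim X^{1/2}\big(\|w\|_{L^2(\mathcal B)}^{1/2}\|\nabla w\|_2^{1/2}+h^{1/3}\|\nabla w\|_2\big).$$
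The norm $\|\cdot\|_G$ is dual to $\|\nabla w\|_2$. Rellich's theorem and Proposition 8(b) therefore give precompactness. ∎

**Proposition 10.** *Suppose $\operatorname{Tr}\gamma=N$, $\mathsf T(\gamma)\le C$, $\|n\|_G\ge c>0$ and $\mathsf T(\gamma)\le\frac12\|n\|_G^2+o(1)$. After a translation and a dilation by a factor of order one, we have $X\to0$, $\mathsf T(\gamma)\to3I/4$, and*
$$\mathsf T(\gamma)-\tfrac12\|n\|_G^2\ge\tfrac I{12}h^2+c_0\,\varepsilon\mathcal E-o(X).$$

*Proof.* By (2.3), $n$ is bounded in $L^1\cap L^{4/3}$, so $\|n-\tilde n\|_G\to0$. Lemma 3(a) applies to $\tilde n$. Translate and dilate so that $n_0$ is an optimizer nearest to $n$. Then $\|n-n_0\|_G\to0$, and $n-n_0$ is $G$-orthogonal to $Z$. By (5.2), $X\to0$ and $\mathsf T(\gamma)\to3I/4$.

Pass to a subsequence along which $X^{-1/2}(n-n_0)\to y$ in $\|\cdot\|_G$ and $\varepsilon\mathcal E/X\to J$. For $w\in C_c^\infty$, combine $\operatorname{Tr}(H-tw)\gamma\ge-\operatorname{Tr}(H-tw)_-$ with Proposition 8(a):
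$$\varepsilon\mathcal E\ge t\int w(n-n_0)-\tfrac32t^2\int u_+^2w^2-o(t^2+h^2).$$
Taking $t=X^{1/2}$ gives $J\ge\langle y,w\rangle-\frac32\int u_+^2w^2$ for all $w$. So $y$ is a function supported in $\{|x|\le R\}$, and $J\ge\int y^2/(6u^2)$.

By (5.3), $\int y=0$. Also $y$ is $G$-orthogonal to $Z$. Lemma 3(b) gives $\frac12\|y\|_G^2\le(1-c_0)J$. Insert this in (5.2). ∎

Write $\operatorname{Ex}_W(A)=\frac{\varepsilon^2}2\iint W(x-y)|A(x,y)|^2$ and $\operatorname{Ex}=\operatorname{Ex}_G$. Kato's inequality gives
$$\operatorname{Ex}(A)\lesssim h^2\varepsilon\operatorname{Tr}|p|AA^*.\tag{5.4}$$

**Lemma 11.** *Suppose $X\to0$, $0\le W\le G$, and $hW(hz)\to G(z)$ pointwise. Then $\operatorname{Ex}_W(\gamma)=\frac{9I}{8q}h^2+o(h^2)$.*

*Proof.* By (5.1), (5.3) and (5.4), $\operatorname{Ex}(\Gamma)=o(h^2)$. So we may take $\gamma=P$.

By Weyl's law, the Weyl symbol of $P$ converges weakly to $1(|p|<u)$, and its $L^2$ norm converges too. Hence, in $L^2(dx\,dz)$,
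$$h^3P(x+hz/2,x-hz/2)\to k(x,z)\,1_{\mathbb C^q},\qquad k(x,z)=(2\pi)^{-3}\int_{|p|<u(x)}\mathrm e^{ipz}dp.$$
The $z$-gradients are bounded in $L^2$. So Hardy's inequality controls the singularity of $G$ at $z=0$. Dirac's integral is $\int|k|^2G\,dz=u_+^4/(16\pi^4)$. Thus
$$h^{-2}\operatorname{Ex}_W(P)\to\frac{qI}{32\pi^4\beta^2}=\frac{9I}{8q}.\qquad∎$$

## 6. The upper bound and the effective theories

**Upper bound.** By (4.7) and (3.1), $\operatorname{Tr}P=N+o(h^{-2})$. By Lemma 7(a), each of $[-h,0)$ and $[0,h]$ contains at least $ch^{-2}$ eigenvalues.

Let $\gamma$ fill the lowest levels of $H$ up to trace $N$. For integer $N$ this is a Slater determinant. Then $\varepsilon\mathcal E=o(h^2)$ and $\mathsf T(\gamma)\to3I/4$. By (5.2) and Lemma 11,
$$\mathsf T(\gamma)-\big(\tfrac12\|n\|_G^2-\operatorname{Ex}(\gamma)\big)\le\Big(\frac1{12}+\frac9{8q}\Big)Ih^2+o(h^2).$$
Dividing by the interaction energy, which is $3I/4+o(1)$, proves "$\le$" in (2.2) for all three theories.

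**Lower bound for HFB.** In the rest of this section, $\lambda=4\pi\beta\kappa_N^{\rm HFB}/h^2$. Take an optimizer $(\gamma,\alpha)$ scaled so that $\mathsf T(\gamma)=1$. By (5.4), $\operatorname{Ex}(\gamma)+\operatorname{Ex}(\alpha)=O(h^2)$. With the upper bound, this shows that Proposition 10 applies.

After the normalization given there, (5.1), (5.3) and (5.4) give $\operatorname{Ex}(\alpha)=o(h^2)$. Therefore
$$(\lambda-1)\big(\tfrac34I+o(1)\big)\ge\Big(\frac1{12}+\frac9{8q}\Big)Ih^2+c_0\,\varepsilon\mathcal E-o(X).\tag{6.1}$$
This proves (2.2) for HFB theory, and hence for HF theory. Comparison with the upper bound also gives $\mathcal E=o(h^{-1})$.

**Proof of Theorem 2.** For each $\eta>0$, Lemma 7(a) gives
$$\operatorname{Tr}(\Gamma^++\Gamma^-)\le\frac{\mathcal E}{\eta h}+\operatorname{Tr}1(|H|\le\eta h)\le(C\eta+o(1))h^{-2}.$$
By (5.1), $\operatorname{Tr}(1+|p|)\alpha\alpha^*=o(h^{-2})$. This proves the first claim. By (5.4), it also gives $\operatorname{Ex}(\alpha)=o(h^3)$.

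Now take $N=N_c^{\rm HFB}(\kappa)$. The massless energy without pairing is
$$\mathcal F(\gamma)=\mathsf T(\gamma)-\lambda\big(\tfrac12\|n\|_G^2-\operatorname{Ex}(\gamma)\big).$$
For the optimizer, $\mathcal F(\gamma)=\lambda\operatorname{Ex}(\alpha)=o(h^3)$.

The projection $\gamma_1=1(H\le h)$ has trace $N+N_1$ with $N_1\asymp h^{-2}$, and it has $X=O(h^2)$. By Lemma 9 and (5.2),
$$\|n-n_1\|_G^2=O(h^2),\qquad\mathcal F(\gamma_1)=-\mu\varepsilon N_1+O(h^2).$$
Fix $\eta>0$ and put $s=\eta/N_1$. The state $(1-s)\gamma+s\gamma_1$ has trace $N+\eta$. By convexity of $\operatorname{Ex}$, its energy is at most
$$(1-s)\mathcal F(\gamma)+s\mathcal F(\gamma_1)+\tfrac{s\lambda}2\|n-n_1\|_G^2=-\mu\varepsilon\eta+o(h^3)<0.$$
Hence $N_c^{\alpha=0}(\kappa)\le N+\eta$ for small $\kappa$. ∎

## 7. The many-body lower bound

Now $\lambda$ is again the many-body constant. Put
$$\lambda'=\lambda+2N^{-2},\qquad\ell=h^{5/9},\qquad\ell_0=h^{9/10},\qquad\sigma=h^{-5/6}.$$

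### 7.1 Tools

Fix a radial $\chi\in C_c^\infty(\{|x|<1\})$ with $0\le\chi\le1$, $\chi=1$ near $0$, $\int\chi^2=1$ and $\int\chi^4\ge0.99$. Let
$$\chi_{r,z}=\chi((\cdot-z)/r),\qquad\mathsf n_{r,z}=\sum_i\chi_{r,z}(x_i).$$
Following Fefferman and de la Llave [12], set
$$G_{a,b}(x-y)=c_\chi\int_a^b\frac{dr}{r^5}\int\chi_{r,z}(x)\chi_{r,z}(y)\,dz,$$
with $c_\chi$ chosen so that $G_{0,\infty}=G$. These kernels are nonnegative and positive definite. The kernel $G_{0,r}$ is supported in $\{|x|\le2r\}$, and $G_{r,\infty}\lesssim1/r$.

For a normalized $\Psi$ with one-body density matrix $\gamma$, and for $W\ge0$, define
$$\mathsf U_W(A,B)=\frac{\varepsilon^2}2\sum_{i\ne j}\langle A_iB_j\Psi,W(x_i-x_j)A_iB_j\Psi\rangle=\frac{\varepsilon^2}2\iint W(x-y)\|a(A_x)a(B_y)\Psi\|^2.$$
Here $A_x=\overline{A(x,\cdot)}$, $a$ is the annihilation operator, and spins are summed. Write $\mathsf U_W=\mathsf U_W(1,1)$. The square root of $\mathsf U_W(A,B)$ is a seminorm in each argument. Since $\|a(f)\|=\|f\|$,
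$$\rho[AA^*]\lesssim h^{-3}\quad\Longrightarrow\quad\mathsf U_W(A,B)\lesssim\|W\|_1\,\varepsilon\operatorname{Tr}B\gamma B^*.\tag{7.1}$$

Suppose that $\|A\|\le1$, that $A=A1_O$ for a set $O$, and that $O$ contains at most $k$ particles on $\operatorname{supp}\Psi$. Then
$$\mathsf U_G(A,A)\le\frac{\kappa_N}{\lambda\kappa_k}\,\varepsilon\operatorname{Tr}|p|A\gamma A^*.\tag{7.2}$$
To see this, apply the $N$-fold tensor power of the isometry $A\oplus(1-A^*A)^{1/2}$ to $\Psi$. Each nonzero component has at most $k$ variables on which $A$ acts, and it is antisymmetric in them. Apply the definition of $\kappa_j\ge\kappa_k$, $j\le k$, in these variables and sum over components.

Finally, let $\theta_y(\mathbf x)$ be real symmetric functions with $\sum_y\theta_y^2=1$. The integral formula for $|D|$ gives, as in [13],
$$\sum_y\langle\theta_y\Psi,\mathsf T\theta_y\Psi\rangle\le\langle\Psi,\mathsf T\Psi\rangle+C\varepsilon h\sum_i\int|\Psi(\mathbf x)|^2\int\frac{\sum_y|\theta_y(\mathbf x^{i,z})-\theta_y(\mathbf x)|^2}{|z|^4}\,dz\,d\mathbf x.\tag{7.3}$$
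Here $\mathbf x^{i,z}$ is $\mathbf x$ with $x_i$ moved by $z$. Fix $\theta\in C_c^\infty(-1,1)$ with $\theta=1$ near $0$ and $\sum_{y\in\mathbb Z}\theta(\cdot-y)^2=1$.

### 7.2 A localized near-optimizer

**Step 1: fixing the scale.** Let $F$ be nonincreasing and Lipschitz, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $g_s(\mathbf x)$ be the average of $F(2^s|x_i-x_j|)$ over all pairs. Let $\psi$ be nondecreasing and Lipschitz, equal to $0$ below $1/3$ and to $1$ above $2/3$. Define
$$\Lambda(\mathbf x)=\int_{\mathbb R}\big(\psi(g_s(\mathbf x))-1_{s<0}\big)\,ds.$$
Then $\Lambda(2^t\mathbf x)=\Lambda(\mathbf x)-t$.

Moving one particle by $z$ changes $g_s$ by at most $CN^{-1}\min(1,2^s|z|)$. This affects $\psi(g_s)$ only if $g_s(\mathbf x)\ge1/4$, which forces $2^s\lesssim\mathsf U(\mathbf x)$. Thus
$$|\Lambda(\mathbf x^{i,z})-\Lambda(\mathbf x)|\lesssim N^{-1}\log\big(1+\mathsf U(\mathbf x)|z|\big).$$
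For the partition $\theta(\Lambda-y)$, the error in (7.3) is therefore at most $ChN^{-2}\langle\mathsf U\rangle$.

Start from a state with $\langle\mathsf T-(\lambda+N^{-2})\mathsf U\rangle<0$. One of its localized pieces has $\langle\mathsf T-\lambda'\mathsf U\rangle<0$. After a dilation, this piece is supported in $\{|\Lambda|\le1\}$. There $g_{-2}>1/3$ and $g_2<2/3$. Hence, on its support,
$$\mathsf U\ge c,\quad\text{and every ball of radius }1/8\text{ contains at most }0.9N\text{ particles.}\tag{7.4}$$

**Step 2: fixing the local particle numbers.** Take $\eta\in C_c^\infty((-\pi,\pi)^3)$ equal to $1$ on $[-2,2]^3$. Let $(f_j)$ enumerate the real and imaginary parts of
$$\langle k\rangle^{-3}\eta(x/r-k')\,\mathrm e^{ik\cdot x/r},\qquad k,k'\in\mathbb Z^3,\quad r\in\{\ell,2\ell,4\ell,\dots\},\quad r\le2N.$$
By Fourier series, every $\chi_{r,z}$ with $\ell\le r\le N$ equals $\sum_jc_jf_j$ with $\sum_j|c_j|\le C$. Moreover,
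$$\int\sum_j|f_j(x+z)-f_j(x)|^2\frac{dz}{|z|^4}\lesssim\sum_r\int\min\Big(1,\frac{|z|^2}{r^2}\Big)\frac{dz}{|z|^4}\lesssim\frac1\ell.$$
For finitely supported integer sequences $y$, put
$$\theta_y(\mathbf x)=\prod_j\theta\Big(\sigma^{-1}\sum_if_j(x_i)-y_j\Big).$$
Since $f_j\to0$ pointwise, $\sum_y\theta_y^2=1$. The sum of squared differences in (7.3) is subadditive under products of partitions. So the localization error is at most $Ch/(\ell\sigma^2)=Ch^{19/9}$.

Choosing one piece and normalizing, we obtain a state $\Psi$ that satisfies (7.4) and
$$\langle\mathsf T-\lambda'\mathsf U\rangle\le o(h^2),\qquad\operatorname*{osc}_{\operatorname{supp}\Psi}\mathsf n_{r,z}\lesssim\sigma\quad(\ell\le r\le N,\ z\in\mathbb R^3).\tag{7.5}$$

**Step 3: the leading order.** Average (7.2) with $A=\chi_{r,z}$ against $dz/r^3$. If all balls of radius $r$ contain at most $k$ particles, we get
$$\mathsf U_{G\cdot(\chi^2*\chi^2)(\cdot/r)}\le\frac{\kappa_N}{\lambda\kappa_k}\big(\langle\mathsf T\rangle+Ch/r\big).\tag{7.6}$$
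Take $r=1/8$ and $k=\lceil0.9N\rceil$. By (1.1), this gives $0.99\langle\mathsf U\rangle\le0.94\langle\mathsf T\rangle+C$. Together with (7.5), it follows that $\langle\mathsf T\rangle\le C$.

By (2.3) and Hölder's inequality, $\langle\mathsf n_{r,z}\rangle\lesssim Nr^{3/4}$. With (7.5), this shows that on $\operatorname{supp}\Psi$
$$\text{every ball of radius }O(\ell)\text{ contains }O(N\ell^{3/4})\text{ particles.}\tag{7.7}$$
So (7.6) and (1.1) give $\mathsf U_{G_{0,\ell}}\lesssim\ell^{1/2}$.

For longer distances, use $\sum_{i<j}\chi_{r,z}(x_i)\chi_{r,z}(x_j)\le\frac12\mathsf n_{r,z}^2$. It gives
$$\mathsf U_{G_{a,b}}\le\frac12\int n\,(G_{a,b}*n)+C\,\mathsf V_{a,b},\qquad\mathsf V_{a,b}=\varepsilon^2\int_a^b\frac{dr}{r^5}\int\operatorname{Var}(\mathsf n_{r,z})\,dz.\tag{7.8}$$
By (7.5) and $\mathsf n_{r,z}\ge0$, we have $\operatorname{Var}(\mathsf n_{r,z})\lesssim\min(\sigma^2,\sigma\langle\mathsf n_{r,z}\rangle)$. Use the first bound when $\operatorname{supp}\chi_{r,z}$ meets $\mathcal B$, and the second otherwise. This gives
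$$\mathsf V_{\ell,N}\lesssim\frac{\varepsilon^2\sigma^2}{\ell^4}+\frac{\varepsilon\sigma}\ell\int_{\mathcal B^c}n\lesssim h^{19/9}+h\int_{\mathcal B^c}n.\tag{7.9}$$
Also $\mathsf U_{G_{N,\infty}}\lesssim h^3$.

Thus $c\le\langle\mathsf U\rangle\le\frac12\|n\|_G^2+o(1)$, and Proposition 10 applies to $\gamma$. Translate and dilate $\Psi$ accordingly. Statements (7.5) and (7.7)–(7.9) persist, with the cutoff lengths $\ell$ and $N$ multiplied by a factor of order one. We keep the same notation for them. Now $X\to0$, and (5.3) gives $\mathsf V_{\ell,N}=o(X)$.

### 7.3 The short distances

**Step 4: pairs of excited particles.** We claim that for $W=G_{0,r}$ with $r\le\ell$,
$$\mathsf U_W(Q,Q)\lesssim r^2X^{1/2}+\ell^{1/2}X.\tag{7.10}$$
Let $\chi_z=\chi_{K\ell,z}$, with $K$ a large constant. Then $\mathsf U_W(Q,Q)$ is bounded by a constant times the integral of $\mathsf U_W(\chi_zQ,\chi_zQ)$ against $dz/(K\ell)^3$. Split
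$$\chi_zQ=A_z+B_z,\qquad A_z=1(|p|>6)\chi_z,\qquad B_z=1(|p|\le6)\chi_z-\chi_zP.$$
Then $\rho[B_zB_z^*]\lesssim h^{-3}$. Apply (7.1) to $\mathsf U_W(B_z,\chi_zQ)$ and $\mathsf U_W(B_z,A_z)$. Apply (7.2) and (7.7) to $\mathsf U_W(A_z,A_z)$. This gives
$$\mathsf U_W(\chi_zQ,\chi_zQ)\lesssim r^2\varepsilon\operatorname{Tr}\chi_z^2\Gamma^++\ell^{1/2}\varepsilon\operatorname{Tr}A_z^*|p|A_z\gamma.$$
The $z$-integral of $A_z^*|p|A_z$ is a Fourier multiplier. It equals $|p|1(|p|>6)$ convolved with a Schwartz function of width $h/(K\ell)$. So it is at most $C|p|1(|p|>5)+Ch^3$. Now (5.3) gives (7.10).

**Step 5: distances between $\ell_0$ and $\ell$.** Write $\chi=\chi_{r,z}$ and $\mathrm d\Gamma(A)=\sum_iA_i$. Then
$$\mathsf n_{r,z}-\operatorname{Tr}\chi P=\mathrm d\Gamma(Q\chi Q)-\mathsf h+\mathsf b+\mathsf b^*,$$
where $\mathsf h=\operatorname{Tr}\chi P-\mathrm d\Gamma(P\chi P)$ and $\mathsf b=\mathrm d\Gamma(P\chi Q)=\int\chi(x)\,a^*(P_x)a(Q_x)\,dx$.

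The anticommutation relations give $0\le\mathsf h\le\operatorname{Tr}\chi P$ and $[\mathsf b,\mathsf b^*]\le\operatorname{Tr}\chi P$. Also $\langle\mathsf h\rangle=\operatorname{Tr}\chi\Gamma^-$. By Cauchy–Schwarz, $\|\mathsf b\Psi\|^2\le\operatorname{Tr}\chi P\cdot\operatorname{Tr}\chi\Gamma^+$. Hence
$$\operatorname{Var}(\mathsf n_{r,z})\lesssim\operatorname{Tr}\chi(P+\Gamma^+)+\operatorname{Tr}\chi P\cdot\operatorname{Tr}\chi(\Gamma^++\Gamma^-)+\Big\langle\sum_{i\ne j}(Q\chi Q)_i(Q\chi Q)_j\Big\rangle.$$
Integrate this, using $\operatorname{Tr}\chi P\lesssim r^3h^{-3}$, (5.3) and (7.10). Since $X\ge h^2$,
$$\mathsf V_{\ell_0,\ell}\lesssim h^3/\ell_0+\ell^2X^{1/2}+\ell^{1/2}X=o(X).$$

**Step 6: distances below $\ell_0$.** Let $W=G_{0,\ell_0}$. We have
$$\|a(f)a(g)\|^2=\|f\|^2\|g\|^2-|\langle f,g\rangle|^2.$$
Therefore
$$\mathsf U_W(P,P)\le Y:=\frac12\int n_P\,(W*n_P)-\operatorname{Ex}_W(P),\qquad Y\lesssim\ell_0^2.$$
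By (7.1), (5.3) and (7.10),
$$\mathsf U_W(P,Q)+\mathsf U_W(Q,Q)\lesssim\ell_0^2X^{1/2}+\ell^{1/2}X.$$
The triangle inequality for $\sqrt{\mathsf U_W}$ now gives
$$\mathsf U_W\le Y+C\big(\ell_0^2X^{1/4}+\ell_0\ell^{1/4}X^{1/2}+\ell^{1/2}X\big)=Y+o(X).$$
Next, (5.1) and (5.3) give
$$\|n-n_P\|_1\le\varepsilon\operatorname{Tr}(\Gamma^++\Gamma^-)+2\varepsilon\|\Gamma\|_{\rm HS}\|P\|_{\rm HS}\lesssim X^{1/4}.$$
Since $W$ is positive definite and $\|W*n_P\|_\infty\lesssim\ell_0^2$,
$$\int n_P\,(W*n_P)\le\int n\,(W*n)+C\ell_0^2X^{1/4}.$$
Lemma 11 applies to $W$, because $\ell_0/h\to\infty$. Hence
$$\mathsf U_W\le\frac12\int n\,(W*n)-\frac{9I}{8q}h^2+o(X).$$

### 7.4 Conclusion

Adding the contributions of all distances gives
$$\langle\mathsf U\rangle\le\tfrac12\|n\|_G^2-\frac{9I}{8q}h^2+o(X).$$
By $\mathsf T\ge\lambda\mathsf U$, (7.5) and Proposition 10, we have $\langle\mathsf U\rangle\to3I/4$. Using (7.5) and Proposition 10 once more,
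$$(\lambda-1)\langle\mathsf U\rangle\ge\langle\mathsf T-\mathsf U\rangle-o(h^2)\ge\Big(\frac1{12}+\frac9{8q}\Big)Ih^2+c_0\,\varepsilon\mathcal E-o(\varepsilon\mathcal E+h^2).$$
This is "$\ge$" in (2.2). Together with §6, it proves Theorem 1. ∎
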